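\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\dd}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{The Seymour--Thomas density conjecture\\and stresses in graphs with no $K_t$ minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Seymour and Thomas conjectured that every sufficiently large $(t-2)$-connected graph with $n$ vertices and more than $(t-2)n-\binom{t-1}2$ edges has a $K_t$ minor. We prove this for every $t$. The edge bound is best possible, and so is the connectivity when $t\ge8$.
We prove a stronger statement about arbitrary graphs with no $K_t$ minor. If a large $(t-2)$-inseparable set falls short of this bound by at most a constant, then it induces a generically $(t-2)$-stress-free graph.
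Stresses are also the main tool. They replace the edge count in contraction arguments, and they vanish on the small fragments that would otherwise prevent contraction.

\medskip
\noindent\textbf{Keywords}\quad Graph minor, extremal function, connectivity, rooted minor, generic rigidity.

\smallskip
\noindent\textbf{MSC 2020}\quad 05C83, 05C35, 05C40, 52C25.
\end{abstract}

\section{Introduction}
We work with finite simple graphs and write $e(G)$ for the number of edges of $G$. Mader~\cite{Mad68} proved that, for $t\le7$, a graph on $n\ge t-2$ vertices with no $K_t$ minor satisfies
\begin{equation}\label{eq:mader}
e(G)\le(t-2)n-\binom{t-1}2.
\end{equation}
This is false for every $t\ge8$. J{\o}rgensen~\cite{Jor94}, Song and Thomas~\cite{ST06} and Zhu~\cite{Zhu21} found the exceptions for $t=8$, $9$ and $10$, respectively. For large $t$ the average degree can be of order $t\sqrt{\log t}$~\cite{Kos84,Tho01}.

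Connectivity often restores a simple formula, and such formulas are behind the recent progress on Hadwiger's conjecture for $t=7$. Dvo\v r\'ak, Norin and Rahman~\cite{DNR26} bounded the density of 5-connected graphs with no minor isomorphic to $K_7$ minus two independent edges. Chang, Deng, Tang and Yang~\cite{CDTY26} found the exact threshold. Kawarabayashi and Simon~\cite{KS26} and Erginsoy~\cite{Erg26a} then treated $K_7$ minus one edge. Each of these results concerns a single target graph.

For general $t$, B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM09} showed that connectivity linear in $t$ forces a $K_t$ minor in all sufficiently large graphs. Norin and Thomas announced that a large $t$-connected graph with no $K_t$ minor becomes planar after deleting $t-5$ vertices, which implies~\eqref{eq:mader} for such graphs. Proofs have appeared for $t=6$~\cite{KNTW18} and $t=7$~\cite{Erg26b}. Seymour and Thomas conjectured that~\eqref{eq:mader} holds for all large $(t-2)$-connected graphs with no $K_t$ minor (see~\cite{ST06}). The exact results above confirm this for $t\le10$. We settle the conjecture in general.

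\begin{theorem}\label{thm:main}
For every $t\ge3$ there is $N$ such that every $(t-2)$-connected graph with $n\ge N$ vertices and more than $(t-2)n-\binom{t-1}2$ edges has a $K_t$ minor.
\end{theorem}

We put $k=t-2$. A vertex set $W$ is \emph{$k$-inseparable} if no two of its vertices are separated by deleting fewer than $k$ other vertices. Place the vertices $v$ of a graph $H$ at generic points $p_v\in\R^d$. A \emph{$d$-stress} is a real function $\omega$ on $E(H)$ such that $\sum_u\omega_{uv}(p_u-p_v)=0$ for every $v$. Let $\nu_d(H)$ be the dimension of the space of $d$-stresses. Counting infinitesimal isometries gives
\begin{equation}\label{eq:count}
\nu_d(H)\ge e(H)-d|V(H)|+\binom{d+1}2\qquad(|V(H)|\ge d).
\end{equation}
Our main result has no connectivity hypothesis on the whole graph.

\begin{theorem}\label{thm:stress}
For all $k\ge1$ and $C$ there is $N$ with the following property. Let $W$ be a $k$-inseparable set in a graph $G$ with no $K_{k+2}$ minor. If $|W|\ge N$ and $e(G[W])\ge k|W|-C$, then $\nu_k(G[W])=0$.
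\end{theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:stress}]
Take $W=V(G)$ and $C=\binom{k+1}2$. By~\eqref{eq:count}, a graph violating~\eqref{eq:mader} has a nonzero $k$-stress.
\end{proof}

Nevo~\cite{Nev07} proved that $\nu_k(G)=0$ for all graphs with no $K_{k+2}$ minor when $k\le4$, and noted that this fails for $k\ge6$. Theorem~\ref{thm:stress} recovers his conclusion for every $k$ near the extremal density. In particular, no subgraph of $G[W]$ on at least $k$ vertices violates~\eqref{eq:mader}, and the large $k$-connected extremal graphs are minimally rigid in $\R^k$. An auxiliary result needs no assumption on order or density.

\begin{theorem}\label{thm:aux}
Every $k$-connected graph $G$ with a $K_k$ subgraph and $\nu_k(G)>0$ has a $K_{k+2}$ minor.
\end{theorem}

Theorem~\ref{thm:main} is sharp in each respect. The join $K_k\vee\overline{K_{n-k}}$ is $k$-connected, has tree-width $k$, and attains~\eqref{eq:mader}. For $t\ge8$, the graph $K_{t-8}\vee K_{2,2,2,2,2}$ is $t$-connected, has no $K_t$ minor, and exceeds~\eqref{eq:mader} by one. Thus a lower bound on $n$ is needed. Gluing copies of this graph along $(t-3)$-cliques gives arbitrarily large $(t-3)$-connected graphs with no $K_t$ minor and the same excess.

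The proof contracts edges that lie in few triangles, as in Mader's argument. To preserve connectivity we use a variant of the lightness method of~\cite{TW05,Dvo26,DNR26,CDTY26}. For large $k$, small dense fragments can lie in one another's boundaries and block every such contraction. We therefore measure density by stresses, whose behaviour under contraction was found by Whiteley~\cite{Whi90} and applied to minors by Nevo~\cite{Nev07}. Lemma~\ref{lem:vanish} shows that the blocking fragments can then be discarded.

Section~\ref{sec:rooted} proves the rooted-minor results. Lemma~\ref{lem:cone} is a stress version of Wollan's theorem on rooted $K_{2,k}$ minors~\cite{Wol08}. Theorems~\ref{thm:cell} and~\ref{thm:triple} describe how a dense graph can reroute disjoint paths passing through it. Section~\ref{sec:strips} arranges many dense pieces in a row and joins the two ends. Its necklaces are adapted from Geelen and Joeris~\cite{GJ16}, and its dense pieces resemble those of Eppstein~\cite{Epp10}. Permuting paths along a linear decomposition is an idea from~\cite{BKMM09,KNTW18,FKMPW14}. Section~\ref{sec:proofs} obtains the exact constant by induction on $k$. The graph minor structure theorem is not used, and we do not estimate $N$.

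\section{Preliminaries}\label{sec:prelim}
The results are immediate for $k=1$, since a 1-stress is supported on cycles. From now on $k\ge2$. For a vertex set $Y$, let $\dd Y$ be the set of vertices outside $Y$ with a neighbour in $Y$. We write $e(Y)$ for the number of edges inside $Y$, and $e(Y,X)$ for the number between disjoint sets $Y,X$. The graph $H+K_X$ is the union of $H$ and the complete graph on $X$.

A \emph{separation} $(U,U')$ covers the vertex set and has no edge between $U\setminus U'$ and $U'\setminus U$. Its order is $|U\cap U'|$. It \emph{splits} $W$ if both differences meet $W$.

A \emph{$j$-fan} from $v$ to $X$ consists of $j$ paths from $v$ to $X$ that share only $v$ and meet $X$ only in their ends. We call $v$ \emph{attached} to $X$ if $v\in X$ or there is a $k$-fan from $v$ to $X$. By Menger's theorem, $v$ is attached precisely when $|\dd Y|\ge k$ for every set $Y\ni v$ disjoint from $X$. We use two consequences without comment. If a set of at least $k$ vertices consists of attached vertices, then there are $k$ disjoint paths from it to $X$. If contracting or deleting an edge destroys the attachment of $v$, then $v$ lies in a set $Y$ disjoint from $X$ with $|\dd Y|=k$. In the first case both ends of the edge lie in $\dd Y$. In the second, it is the only edge from some vertex of $\dd Y$ to $Y$.

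\begin{theorem}\label{thm:inputs}
The following statements are known.
\begin{enumerate}
\item We have $\nu_d(K_n)=0$ for $n\le d+1$. Deleting an edge lowers $\nu_d$ by at most one.
\item If $uv$ lies in at most $d-1$ triangles of $H$, then $\nu_d(H/uv)\ge\nu_d(H)$~\cite{Whi90,Nev07}.
\item If $x$ is adjacent to all other vertices of $H$, then $\nu_d(H)=\nu_{d-1}(H-x)$~\cite{Whi83}.
\item Graphs with no $K_{k+2}$ minor have bounded average degree. For every $\delta>0$ there is $b$ such that the edges of any such graph on $n$ vertices can be partitioned into subgraphs of order at most $b$ and total order at most $(1+\delta)n$~\cite{AST90,Fre87}.
\item Let $z_1,\dots,z_n$ be vertices of a connected graph, with repetitions allowed and $n$ large in terms of $s$. For some $s$ indices, either one vertex is joined to the $z_i$ by otherwise disjoint paths, or one path is joined to the $z_i$ by disjoint paths that meet it in the order of the indices.
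\end{enumerate}
\end{theorem}
Statement (2) is usually given in the case $\nu_d(H/uv)=0$. The general case follows by applying it to a maximal stress-free subgraph of $H/uv$ containing the edges from the new vertex to the common neighbours. Statement (4) comes from recursive use of the separator theorem. Statement (5) is the star--comb lemma combined with the Erd\H os--Szekeres theorem.

\begin{lemma}\label{lem:sub}
If $(V_1,V_2)$ is a separation of $H$ and $S=V_1\cap V_2$ has at most $d+1$ vertices, then
\[
\nu_d(H)\le\nu_d(H[V_1])+\nu_d(H[V_2]+K_S).
\]
\end{lemma}
\begin{proof}
Restrict a stress to the edges outside $H[V_1]$. The unbalanced forces act on $S$ and have zero resultant and moment. The edges of a simplex resolve such a load uniquely. This defines a linear map to the stresses of $H[V_2]+K_S$, whose kernel consists of the stresses of $H[V_1]$.
\end{proof}

\begin{lemma}\label{lem:vanish}
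Let $(V_1,V_2)$ be a separation of $H$ of order at most $d+1$, and let $Y\subseteq V_1\cap V_2$ have $p\ge1$ vertices. Suppose that $\dd Y$ lies in a $d$-set $T$ disjoint from $Y$, with $|T\setminus V_1|,|T\setminus V_2|\ge p-1$. Then every $d$-stress vanishes on the edges meeting $Y$.
\end{lemma}
\begin{proof}
Adding isolated vertices, assume that $S=V_1\cap V_2$ has size $d+1$. Put $\hat v=(p_v,1)$. Extend a stress to a symmetric matrix, with diagonal chosen so that $\sum_u\omega_{vu}\hat u=0$ for every $v$. Take the exterior product of this equation with $\hat v$ and sum over $v\in V_1\setminus S$. Terms with both vertices in $V_1\setminus S$ cancel. Hence
\begin{equation}\label{eq:system}
\sum_{u\in Y\cup T}\omega_{yu}\hat u=0\quad(y\in Y),\qquad
\Bigl(\sum_{a\in T\setminus V_2,\ y\in Y}\omega_{ya}\,\hat a\wedge\hat y\Bigr)\wedge\bigwedge_{s\in S\setminus Y}\hat s=0.
\end{equation}
This is a linear system in the entries $\omega_{yu}$, which are symmetric on $Y$. Its coefficients are polynomial in the vectors, and rescaling the vectors only rescales the unknowns. It therefore suffices to find one choice of vectors in $\R^{d+1}$ for which zero is the only solution.

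Write $Y=\{y_1,\dots,y_p\}$. Choose $a_1,\dots,a_{p-1}\in T\setminus V_2$ and $b_1,\dots,b_{p-1}\in T\setminus V_1$. Take a basis consisting of $f_1,\dots,f_p$, of $g_1,\dots,g_{p-1}$, and of the vectors $\hat u$ for the other $d-2p+2$ vertices of $T$. Put
\[
\hat y_j=f_j,\qquad \hat a_i=g_i+f_i,\qquad \hat b_i=-g_i-f_i-f_{i+1}.
\]
Choose the remaining vectors so that those of $S\setminus Y$ span the same space as the basis vectors other than the $f_j$. Put $x_{j,i}=\omega_{y_ja_i}$ and $x_{j,0}=x_{j,p}=0$. The first equation gives $\omega_{y_jb_i}=x_{j,i}$ and $\omega_{y_jy_l}=x_{j,l-1}$, and all other entries vanish. Symmetry gives $x_{j,l-1}=x_{l,j-1}$. The second equation gives $x_{j,i}=x_{i,j}$ for $1\le i,j\le p$. Thus, for $1\le i<p$, we have $x_{1,i}=x_{i+1,0}=0$ and $x_{j,i}=x_{i+1,j-1}=x_{j-1,i+1}$ when $j\ge2$. Induction on $j$ finishes the proof.
\end{proof}

\section{Rooted minors}\label{sec:rooted}
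\subsection{Double cones}
A \emph{double cone} rooted at a $k$-set $X$ consists of $k+2$ disjoint connected sets. Each vertex of $X$ lies in its own set, and the two remaining sets are adjacent to each other and to all the rest.

\begin{lemma}\label{lem:link}
Let $L$ be a subgraph of $G$, and let $X\subseteq V(G)$ with $V(L)\not\subseteq X$. Suppose that every vertex of $L-X$ is attached to $X$ and has degree at least $k$ in $L$. Then there are a connected set $F\subseteq V(L)\setminus X$ and $k$ disjoint paths from $\dd_LF$ to $X$ in $G-F$.
\end{lemma}
\begin{proof}
Choose a minimal nonempty $F\subseteq V(L)\setminus X$ such that $G-F$ has $|\dd_LF|$ disjoint paths from $\dd_LF$ to $X$. The set $V(L)\setminus X$ qualifies, and minimality makes $F$ connected. Suppose that $|\dd_LF|<k$. The set $F\cup\dd_LF$ has more than $k$ vertices, so it is joined to $X$ by $k$ disjoint paths. An augmenting path gives $|\dd_LF|+1$ disjoint paths that meet this set only in their ends, which are $\dd_LF$ and one vertex $y\in F$. Then $F\setminus\{y\}$ is nonempty and contradicts minimality.
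\end{proof}

\begin{lemma}\label{lem:cone}
Let $|X|=k$, and let $Y\subseteq V(G)\setminus X$ be a nonempty set of vertices attached to $X$. Put $\rho=e(Y)+e(Y,X)-k|Y|$. Suppose that
\begin{enumerate}
\item $\nu_k(G[X\cup Y]+K_X)>0$, or
\item $\rho\ge0$ and some vertex of $X$ has no neighbour in $Y$.
\end{enumerate}
Then $G$ has a double cone rooted at $X$. Condition (1) holds whenever $\rho>0$.
\end{lemma}
\begin{proof}
The last assertion is~\eqref{eq:count}. Choose a counterexample minimizing $|V(G)|+|Y|$.

Suppose that a proper subset $F$ of $V(G)\setminus X$ meets $Y$ and has $|\dd F|=k$. A double cone in $G[F\cup\dd F]$ rooted at $\dd F$ would extend to $X$ along a fan. Hence this smaller graph, with the sets $\dd F$ and $Y\cap F$, satisfies neither condition. If $Y$ satisfies (1), then so does $Y\setminus F$, by Lemma~\ref{lem:sub}. If $Y$ satisfies (2), removing $F$ does not lower $\rho$. Moreover $Y\not\subseteq F$, since otherwise the smaller graph would satisfy (1) or (2). In both cases $Y\setminus F$ contradicts minimality.

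Thus contracting any edge with an end outside $X$ preserves all attachments. A vertex outside $X\cup Y$ can be contracted into a neighbour, or deleted if isolated. This preserves (1), and it either preserves (2) or makes $\rho$ positive. Hence $V(G)=X\cup Y$. Every root now has a neighbour in $Y$, so (1) holds.

Choose $v\in Y$. By Theorem~\ref{thm:inputs}(2), every edge at $v$ lies in at least $k$ triangles of $G+K_X$. In particular, $v$ has a neighbour in $Y$. The vertices of $Y\setminus\{v\}$ remain attached in $G-v$, because no set $F$ as above exists. Apply Lemma~\ref{lem:link} to $G-v$ and $L=G[N(v)]$. The resulting paths, the resulting connected set and $\{v\}$ form a double cone.
\end{proof}

\subsection{Cells}
A \emph{cell} is a graph $B$ with sets $I,O$ of \emph{left} and \emph{right terminals}, of the same size $c\le k$, that are joined by $c$ disjoint paths. Such a family of paths is a \emph{linkage}, and its members are \emph{tracks}. The sets $I,O$ may intersect. We put $Z=I\cup O$ and call the other vertices \emph{interior}.

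A \emph{cut} is a $c$-set meeting every $I$--$O$ path. A cut $S$ divides $B$ into two cells with terminals $I,S$ and $S,O$. A cell is \emph{elementary} if its only cuts are $I$ and $O$. Every cell can be divided into a sequence of elementary cells. In an elementary cell, Menger's theorem shows that each interior vertex is avoided by some linkage. It also shows that contracting an edge contained in neither $I$ nor $O$ leaves a cell. A \emph{reduction} is a cell obtained by such contractions, by deleting edges or interior vertices, and by passing to one side of a cut. In the last operation the tracks on the other side are contracted.

A \emph{routing} consists of $c$ disjoint connected sets, each containing one left and one right terminal. It defines a bijection $I\to O$. Two left terminals \emph{touch} if their sets are adjacent in some routing. To \emph{divide} a set is to partition it into a connected left part and a connected right part containing the respective terminals. Two left terminals \emph{cross} if, in some routing, their sets can be divided so that both left parts are adjacent to both right parts. A \emph{triple cross} is a routing with three divided sets in which at least eight of the nine left--right pairs are adjacent.

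Let $\Gamma$ be the group of permutations of $I$ generated by the maps $\pi^{-1}\pi'$, where $\pi,\pi'$ come from routings. Two left terminals are \emph{neighbours} if they are the image of a touching pair under $\Gamma$. The \emph{classes} are the components of the graph on $I$ formed by the images of crossing pairs. The group $\Gamma$ permutes the classes. A crossing pair gives a transposition, so $\Gamma$ contains every permutation of each class. Consequently any two members of a class are the image of a crossing pair, and a neighbour of one member is a neighbour of all the others. Touching pairs, crossing pairs and triple crosses all lift from reductions.

\begin{theorem}\label{thm:cell}
Suppose that a cell contains a set $Y$ of interior vertices attached to $Z$ with
\[
e(Y)+e(Y,I)>\Bigl(k-\frac1{k+1}\Bigr)|Y|.
\]
Then one of the following holds.
\begin{enumerate}
\item We have $c=k$, and all left terminals are pairwise neighbours.
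\item There is a class $J\subseteq I\setminus O$ whose set $T$ of neighbours outside $J$ satisfies $2|J|+|T|\ge k$. If equality holds, the members of $T$ are pairwise neighbours.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:triple}
Let $k=2m$, where $m\ge3$ is odd, and let $B$ be a cell with $m$ tracks. Suppose that $K_I\subseteq H\subseteq B+K_I$, that every vertex of $H$ is attached to $Z$, and that $\nu_k(H)>0$. Then $B$ has a triple cross.
\end{theorem}

It suffices to prove each theorem for a reduction. For Theorem~\ref{thm:cell}, note that lifting can only enlarge $J$ and $J\cup T$.

\subsection{Irreducible cells}
Let $(d,\eta)$ be $(k-1,k/(k+1))$ for Theorem~\ref{thm:cell}, and $(k,0)$ for Theorem~\ref{thm:triple}. A \emph{state} is a reduction $B$ of the given cell, together with a graph $H$ such that $K_I\subseteq H\subseteq B+K_I$, every vertex of $H$ is attached to $Z$, and
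\[
\Psi(H)=\nu_d(H)-\eta\,|V(H)\setminus I|>0.
\]
States exist. In the first case, $H=B[Y\cup I]+K_I$ satisfies $\nu_{k-1}(H)\ge e(Y)+e(Y,I)-(k-1)|Y|$ by~\eqref{eq:count}. Fix a state minimizing $|V(B)|+|E(B)|$, and then $|V(H)|+|E(H)|$.

The cell $B$ is elementary. Indeed, any other cut $S$ gives two smaller cells, to which we assign the corresponding parts of $H$, adding $K_S$ on the right. Attachments persist. By Lemma~\ref{lem:sub}, one of the two parts has positive $\Psi$.

For a set $Y$ of interior vertices, put $Y^\circ=Y\cap V(H)$. Call $Y$ \emph{tight} if $Y^\circ\ne\varnothing$ and $|\dd Y|=k$. Boundaries are taken in $B$. An interior vertex is \emph{free} if it lies in the boundary of no tight set. Contracting an edge at a free vertex preserves all attachments. A tight set $Y'$ \emph{traps} a tight set $Y$ if
\[
Y^\circ\subseteq\dd Y'\qquad\text{and}\qquad|Y'\cap\dd Y|\ge|Y^\circ|.
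\]
The next lemma is a form of Mader's uncrossing argument for fragments~\cite{Mad88}.

\begin{lemma}\label{lem:uncross}
Let $Y,Y'$ be tight.
\begin{enumerate}
\item We have $|\dd Y\setminus(Y'\cup\dd Y')|\ge|Y\cap\dd Y'|$.
\item If $Y^\circ\subseteq\dd Y'$, then one of $Y,Y'$ traps the other.
\item If $Y^\circ$ meets $\dd Y'$ and neither set traps the other, then some tight $Y''\subsetneq Y$ has $Y\cap\dd Y'\subseteq\dd Y''$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar Y$ be the complement of $Y\cup\dd Y$, and define $\bar Y'$ similarly. For $P\in\{Y,\bar Y\}$ and $Q\in\{Y',\bar Y'\}$, the boundary of the corner $P\cap Q$ lies in its \emph{rim}
\[
(P\cap\dd Y')\cup(\dd Y\cap Q)\cup(\dd Y\cap\dd Y').
\]
The sizes of opposite rims sum to $2k$. The rim of $\bar Y\cap\bar Y'$ contains $\dd(Y\cup Y')$, so it has at least $k$ vertices. This gives (1). Any other corner meeting $H$ also has at least $k$ boundary vertices.

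Suppose that $Y^\circ\subseteq\dd Y'$. If $\bar Y\cap Y'$ meets $H$, the bound on its rim shows that $Y'$ traps $Y$. Otherwise $Y'^\circ\subseteq\dd Y$, and the set containing more vertices of $H$ traps the other, with ties broken arbitrarily. This proves (2).

Under the hypothesis of (3), assertion (2) shows that either $Y\cap Y'$ meets $H$, or both $Y\cap\bar Y'$ and $\bar Y\cap Y'$ do. Then $Y\cap Y'$ or $Y\cap\bar Y'$, respectively, is tight and its boundary equals its rim.
\end{proof}

\begin{lemma}\label{lem:delete}
Suppose that $Y$ is trapped and $H'\subseteq H$. Deleting $Y^\circ$ lowers $\nu_d(H')$ by at most $|Y^\circ|$. It does not lower $\nu_d(H')$ if $d=k$ or if some vertex of $\dd Y$ is absent from $H'$.
\end{lemma}
\begin{proof}
Let $Y'$ trap $Y$. The separation of order $k$ at $\dd Y'$ has at least $|Y^\circ|$ vertices of $\dd Y$ strictly on each side, by Lemma~\ref{lem:uncross}(1). If $d=k$, apply Lemma~\ref{lem:vanish} to $Y^\circ$ with $T=\dd Y$. If $d=k-1$, choose $z\in\dd Y$, absent from $H'$ if possible. Delete the at most $|Y^\circ|$ edges from $z$ to $Y^\circ$, and use $T=\dd Y\setminus\{z\}$.
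\end{proof}

\begin{lemma}\label{lem:heavy}
Suppose that a tight set exists. After deleting some interior vertices from $H$, none if $d=k$, there is a tight set $Y$ with the following property. Every vertex of $Y^\circ$ is free and has positive degree in $H$, and each edge of $H$ meeting $Y^\circ$ lies in at least $d$ triangles of $H$.
\end{lemma}
\begin{proof}
If $d=k$, then Lemma~\ref{lem:delete} and minimality show that no set is trapped. In general, let $Y_0$ be minimal among the tight sets that trap another. If there are none, let $Y_0$ be any tight set. Let $Y$ be a minimal tight subset of $Y_0$.

Suppose that $Y'$ traps $Y$. No tight $Y''\subsetneq Y_0$ has $Y^\circ\subseteq\dd Y''$. Otherwise one of $Y,Y''$ would trap the other, and both are proper subsets of $Y_0$. By Lemma~\ref{lem:uncross}(3), one of $Y_0,Y'$ therefore traps the other. In either case, some trapped set $Y_2$ itself traps a set $Y_1$. Delete $Y_1^\circ$ and then $Y_2^\circ$. With $p=|Y_1^\circ|\le k$, Lemma~\ref{lem:delete} shows that $\Psi$ changes by at least $-p+\eta(p+1)\ge0$. This contradicts minimality, so $Y$ is not trapped.

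While $Y$ traps a set, delete from $H$ the vertices in that set. Tightness and trapping always refer to the current $H$. All deleted vertices lie in $\dd Y$, so $\Psi$ falls by at most $k(1-\eta)=\eta$ when $d=k-1$. The set $Y$ remains a minimal tight set and is still not trapped. At the end, Lemma~\ref{lem:uncross}(3) shows that every vertex of $Y^\circ$ is free. If one of them is isolated in $H$, delete it from $H$. If one has an edge in fewer than $d$ triangles, contract that edge. Either operation raises $\Psi$ by at least $\eta$ and gives a smaller state.
\end{proof}

Call a cell \emph{rich} if it satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] It has no interior vertex, and some track of some linkage is an edge lying in at least $k-1$ triangles of $B+K_I$.
\item[(b)] It has interior vertices, and every edge with an interior end lies in at least $k-1$ triangles of $B+K_I$. Every nonempty interior set $F$ has $|\dd F|\ge k$, with equality only if $\dd F\subseteq Z$.
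\end{enumerate}

\begin{lemma}\label{lem:rich}
A cell satisfying the hypothesis of Theorem~\ref{thm:cell} has a rich reduction.
\end{lemma}
\begin{proof}
Take the minimal state with $d=k-1$, and first suppose that it has no tight set. Contractions and edge deletions then preserve attachments. By minimality, $H$ contains every interior vertex and every edge with an interior end. Moreover, each edge of $H$ contained in neither $I$ nor $O$ lies in at least $k-1$ triangles. If there are interior vertices, (b) follows. Otherwise $H$ has an edge from $I\setminus O$ to $O\setminus I$, since $\nu_d(K_I\cup K_O)=0$ by Lemma~\ref{lem:sub}. Contracting that edge leaves a cell, so it is a track of a linkage. This gives (a).

Now suppose that a tight set exists. Consider all reductions $B$, with an interior set $Y$ and a graph $H\subseteq B+K_I$, for which $|\dd Y|=k$ and $Y^\circ\ne\varnothing$, subject to two conditions. Every vertex of $Y^\circ$ is attached to $Z$ and has positive degree in $H$. Every edge of $H$ meeting $Y^\circ$ lies in at least $k-1$ triangles of $H$. Lemma~\ref{lem:heavy} gives an example. Choose one minimizing $|V(B)|+|E(B)|$, and then $|Y|$. In what follows we preserve only the attachments of $Y^\circ$.

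We claim that $B$ is elementary. Let $S$ be another cut. A track through $S\cap Y$ leaves $Y$ on both sides of $S$. Hence $\dd Y$ has at least $|S\cap Y|$ vertices strictly on each side. If a vertex of $Y^\circ$ is strictly on one side, the part of $Y$ strictly on that side has at most $k$ neighbours, and so exactly $k$. This gives a smaller example. Otherwise $Y^\circ\subseteq S$. A vertex $y\in Y^\circ$ has degree at least $k$ in $H$, so it has an $H$-neighbour $z\notin S$. The common neighbours of $y,z$ lie in $Y^\circ\cup\dd Y$ and avoid the side opposite to $z$. There are at most $k-2$ of them, a contradiction.

If an interior set $Y'$ meets $Y^\circ$ and has $|\dd Y'|=k$, submodularity gives $|\dd(Y\cap Y')|=k$. Thus $Y\subseteq Y'$. It follows that contracting an edge with an end in $Y$ preserves attachments, and hence $Y=Y^\circ$. Suppose that an edge $yz$ with $y\in Y$ is absent from $H$. Since it cannot be deleted, $z\in\dd Y$ and $yz$ is its only edge to $Y$. Also $|Y|\ge2$, because $y$ has at least $k$ neighbours in $H$. Remove $z$ from $H$, contract $yz$, and replace $Y$ by $Y\setminus\{y\}$. This again gives a smaller example.

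Finally, a fan gives $k$ disjoint paths from $\dd Y$ to $Z$ avoiding $Y$. The last edge of a nontrivial one could be contracted, so $\dd Y\subseteq Z$. Any interior vertex outside $Y$ could now be contracted or deleted. Thus $Y$ is the whole interior, and (b) holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cell}}
By Lemma~\ref{lem:rich}, assume that $B$ is rich. We treat (b), and return to (a) at the end. The idea is to push all tracks outside one class as far as possible towards that class, in the manner of Tutte's rerouting arguments~\cite{Tut63}.

A track is \emph{short} if it has no interior vertex. Suppose that some linkage consists of short tracks, and take a component of the interior. It has at least $k$ neighbours. If they lie on distinct tracks, outcome (1) holds. Otherwise reroute one track through this component, call the new track $Q$, and call the replaced edge \emph{spare}. If no linkage consists of short tracks, choose one with as many short tracks as possible, and let $Q$ be a track that is not short.

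Let $J$ be the class of the left end of $Q$, and put $m=|J|$. Let $Z_0$ consist of the ends of the short tracks starting in $J$. For a track starting outside $J$, a \emph{bag} is a connected set containing that track and no other terminal, in which any two vertices are joined to the two ends by disjoint paths. A one-vertex track is its own only bag. Choose disjoint bags for these tracks, with maximal union subject to the following condition. After deleting the bags, $Z_0$ and any spare edge, the remaining graph $R$ is a cell whose terminals are the ends of the remaining tracks. No linkage of $R$ has a short track. Divide $R$ into elementary cells.

\step{Case 1. One of these cells, $R_0$, has an interior vertex.}
Let $S_1,S_2$ be its terminal sets, and let $F$ be a component of its interior. We claim that no bag contains two vertices $z_1,z_2$ of $\dd_BF$. Otherwise label them so that the bag has disjoint paths from its left end to $z_1$ and from $z_2$ to its right end. Add $z_1,z_2$ and their edges to $F$ to the graph $R_0$. The result has $|S_1|+1$ disjoint paths from $S_1\cup\{z_1\}$ to $S_2\cup\{z_2\}$. Indeed, a smaller separating set would be $S_1$ or $S_2$, and both miss a path from $z_1$ to $z_2$ through $F$.

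If one of these paths joins $z_1$ to $z_2$, it enlarges the bag. Otherwise we obtain an element of $\Gamma$ that maps the left end of the bag into $J$ and maps exactly one member of $J$ outside $J$. This is impossible for $m\ge2$, since $\Gamma$ permutes the classes. If $m=1$, both paths meet $F$. Join them within $F$, and divide the bag between $z_1$ and $z_2$. The left end of the bag then crosses the member of $J$, again a contradiction.

Let $h$ bags meet $\dd_BF$. Since $\dd_BF$ lies in $S_1\cup S_2\cup Z_0$ and the bags, we have $k\le|\dd_BF|\le2m+h$. There are fewer than $k$ bags, so $F$ meets or is adjacent to a track starting in $J$. Thus the left ends of these $h$ bags are neighbours of $J$. It remains to show that they touch pairwise when $2m+h=k$.

In that case (b) gives $\dd_BF\subseteq Z$. If there is a spare edge, the linkage of short tracks avoids $F$, and we are done. Otherwise let $z_1,z_2\in\dd_BF$ lie in different bags. Choose a neighbour $v\in F$ of $z_1$, and let $L$ be the subgraph of $B+K_I$ induced by $N(v)$. Its minimum degree is at least $k-1$. Choose a maximal connected set $P$ with $z_2\in P\subseteq(F\setminus\{v\})\cup\{z_2\}$ such that $R_0-v-P$ has a linkage. If $P$ meets $L$, the two left ends touch through $v$ and $P$. Suppose that it does not, and divide $R_0-v-P$ into elementary cells.

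Suppose that a vertex of $F$ is interior to one of these cells, and let $F'$ be its component in that interior. By maximality, $F'$ has no neighbour in $P$. Its boundary in $B$ therefore lies in two cuts, $Z_0$, the $h-1$ other bag vertices of $\dd_BF$, and $\{v\}$. These are at most $k$ vertices, one of which is interior. This contradicts (b). Hence every vertex of $L$ in $R_0$ lies on one of the cuts. Each union of two consecutive cuts, $Z_0$ and the $h-1$ bag vertices has size at most $k-1$. These unions give a path-decomposition of $L$, with the added edges on $I$ in the first set. Thus $L$ has a vertex of degree at most $k-2$, a contradiction.

\step{Case 2. None of the elementary cells has an interior vertex.}
Let $uu'$ be the first edge of a track of $R$. Then $u'$ is interior in $B$, so $u,u'$ have at least $k-1$ common neighbours in $B+K_I$. Suppose that a bag contains two of them, labelled $z_1,z_2$ as in Case~1. The edges $z_1u'$ and $uz_2$ belong to $B$, and they make the left end of the bag cross $u$. Thus each bag contains at most one common neighbour. Let $h$ bags contain one. Each of these bags is adjacent to $u'$.

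Unless the spare edge is used, the common neighbours in $R$ lie in the elementary cell containing $uu'$. Each other track starting in $J$ then contains at most two common neighbours, and the track through $uu'$ contains none. Hence $2(m-1)+h\ge k-1$, and outcome (2) holds with strict inequality. If the spare edge supplies one more common neighbour, we still have $2m+h\ge k$. In this case we route along the spare edge, and the $h$ bags touch pairwise through the unused vertex $u'$.

Under condition (a), the count in Case~2 applies to the given edge, with the tracks outside its class as bags. This proves Theorem~\ref{thm:cell}.\qed

\subsection{Proof of Theorem~\ref{thm:triple}}
Take the minimal state with $d=k$. Then $\nu_k(H)=1$, and $H$ has at least $k+2$ vertices. As $|Z|\le2m=k$, the interior is tight and $I\cap O=\varnothing$. Choose $Y$ by Lemma~\ref{lem:heavy}. Let $H'$ be the subgraph of $H$ induced by $Y^\circ$ and its $j\le k$ neighbours. All degrees in $H'$ are at least $k+1$, and $\nu_k(H')\le1$. By~\eqref{eq:count},
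\[
\sum_{y\in Y^\circ}d_H(y)\le2k|Y^\circ|+j(k-1)-k(k+1)+2<2k|Y^\circ|.
\]
Choose $v\in Y^\circ$ of degree less than $2k$, and put $L=H[N_H(v)]$. Then $L$ has at most $4m-1$ vertices and minimum degree at least $2m$. The graph $B-v$ is a cell. Since $v$ is free, all vertices of $L$ are attached to $Z$ in $B-v$. We shall use no edge between two left terminals, so the edges added on $I$ do no harm.

\step{Case 1. $L$ is $(m+2)$-connected.}
Contract $2m$ disjoint paths from $Z$ to $L$ in $B-v$, so that $Z\subseteq V(L)$. Each left terminal has at least $m+1$ neighbours among the at most $3m-1$ vertices of $L-I$. Among any three left terminals, some two, $l_1,l_2$, therefore have two common neighbours $x,y\notin I$. In $L-\{l_1,l_2\}$, take $m$ disjoint paths from $(I\setminus\{l_1,l_2\})\cup\{x,y\}$ to $O$. Use $\{l_1\},\{l_2\}$ as left parts and the paths from $x,y$ as right parts.

Deleting $l_1,l_2$ and the right ends of the other $m-2$ paths leaves $L$ connected. In the remaining graph take a shortest path from one of those paths, say $P$, to the two right parts. Add its internal vertices to $P$. Divide $P$ just before its right end, and add $v$ to the right part. This is a triple cross.

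\step{Case 2. $L$ has a separating set $\Sigma$ with $|\Sigma|\le m+1$.}
Let $F$ be a smallest component of $L-\Sigma$, and write $|F|+|\Sigma|=2m+1+f$. Each vertex of $F$ has at most $f$ nonneighbours in $F\cup\Sigma$, and $|F|\ge m+f$. The bound on $|V(L)|$ gives $f\le(|\Sigma|-3)/2$. Since $m$ is odd, $0\le f\le(m-3)/2$. Choose a $2m$-set $X\subseteq F\cup\Sigma$ containing as many vertices of $F$ as possible, and call those vertices \emph{high}. Take $2m$ disjoint paths from $Z$ to $X$ in $B-v$.

If $f=0$, contract these paths. At least $m$ terminals are high, and they are adjacent to all other terminals. Hence there is a linkage consisting of edges. Two high terminals lie on the same side. Their tracks and any third track, with $v$ added to its part on that side, form a triple cross.

Suppose that $f\ge1$. There are at least $m+1$ high vertices, and any two have at least $2m-2-2f\ge m+1$ common neighbours in $X$. Thus no cut separates two high vertices. We maintain a current cell, initially $B-v$, that contains all high vertices. We also maintain disjoint paths from its terminals to all its vertices in $X$. If the cell is not elementary, pass to a side of a cut containing all high vertices, and truncate the paths. Otherwise contract the first edge of a nontrivial path. No two vertices of $X$ are identified. When this process ends, every vertex of $X$ in the current cell is a terminal.

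Fix a linkage of this cell. Two high vertices $a,b$ are the left and right ends of one track. Their common neighbours lie in the current cell, and at least $m+1$ of them are terminals. Hence two other tracks have distinct ends that are all adjacent to both $a$ and $b$. Dividing the three tracks gives seven of the nine adjacencies. The vertex $v$ supplies an eighth.\qed

\section{Strips}\label{sec:strips}
Throughout this section $G$ has no $K_{k+2}$ minor, and $(U,U')$ is a separation of order at most $C$. We are given sets $D\subseteq U$ and $W\subseteq U'$ such that $|D|\le C$, the set $W\cup D$ is $k$-inseparable, and
\begin{equation}\label{eq:dense}
\text{every $Y\subseteq W$ meets at least $k|Y|-C$ edges of $G[W]$.}
\end{equation}
A minor \emph{respects} $U$ if it is formed without deleting any part of $G[U]$, identifying two vertices of $U$, or contracting an edge with an end in $U\setminus U'$. The words \emph{long} and \emph{many} refer to lower bounds chosen in reverse order. The number of steps is bounded independently of these choices, so each bound is met when $|W|$ is sufficiently large.

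\subsection{Finding a strip}
A \emph{strip} is a sequence of induced subgraphs $B_1,\dots,B_M$ that are cells with $c$ tracks and terminal sets $I_i,O_i$, where $O_i=I_{i+1}$. Each $I_i\cap O_i$ is the same set $A$ of \emph{apices}. Consecutive cells meet in their common terminals, and other pairs meet in $A$. Every edge at a vertex of the strip outside $I_1\cup O_M$ lies in a cell.

\begin{lemma}\label{lem:strip}
Given $M$, if $|W|$ is sufficiently large, then one of the following holds.
\begin{enumerate}
\item For some $k$-set $A$, at least $M$ components of $G-A$ meet $W$ and are adjacent to every vertex of $A$.
\item A minor $G'$ respecting $U$ contains a strip of $M$ cells with these properties.
\begin{enumerate}
\item[(S1)] We have $|A|<c$, and the strip meets $U$ only in $A$, which lies in $U'$.
\item[(S2)] Each cell satisfies the hypothesis of Theorem~\ref{thm:cell}.
\item[(S3)] The interior of each $B_i$ contains $k$ disjoint connected sets, called beads. Each bead meets $W$, is adjacent to every apex, and meets every $I_i$--$O_i$ path in $B_i-A$.
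\item[(S4)] Every vertex of $D$ is attached to $I_1\cup O_M$ in $G'$.
\item[(S5)] If $c<k$, then $G'=G$.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Dense pieces.}
Put $\lambda=k-1/(k+1)$. Apply Theorem~\ref{thm:inputs}(4) to $G[W]$ with $(1+\delta)\lambda<k$. By~\eqref{eq:dense}, many of the resulting subgraphs have more than $\lambda$ edges per vertex. By the sunflower lemma, many of these meet pairwise in one set $A_0$. Discard the boundedly many that have an edge inside $A_0$. From each remaining subgraph keep a suitable component outside $A_0$. After shrinking the family and $A_0$, we have many disjoint connected \emph{pieces} $Y\subseteq W$ of size at most $b$. Each is adjacent to every vertex of $A_0$ and satisfies
\[
e(Y)+e(Y,A_0)>\lambda|Y|.
\]

\step{A necklace.}
A \emph{necklace} consists of a set $A\supseteq A_0$ and disjoint connected \emph{beads} $P_1,\dots,P_n$ in $G-A$. Each bead contains a designated piece, is adjacent to every vertex of $A$, and is adjacent to the next bead. We first ignore the last requirement and start with the pieces as beads.

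If $|A|\ge k$, keep $k$ of its vertices. No component of $G-A$ contains two beads. Otherwise a shortest path between two beads would make them adjacent, and contracting other beads into $A$ would give a $K_{k+2}$ minor. Thus (1) holds. If $|A|<k$, all beads lie in one component of $G-A$. Extend them to a partition of it. Their adjacency graph has a long path or a vertex of large degree. A long path gives a necklace. In the other case, apply Theorem~\ref{thm:inputs}(5) inside the bead of large degree. This gives a necklace or a new vertex of $A$. After at most $k$ rounds we have (1) or a long necklace. As just observed, every long necklace has $|A|<k$.

The \emph{frame} of a necklace contains the edges within beads, between consecutive beads, and from beads to $A$. Its \emph{width} is $|A|$ plus the maximum number of disjoint $P_1$--$P_n$ paths in the frame minus $A$. For a vertex $y$ in the designated piece of an inner bead, let $\phi(y)$ be the largest $j\le k$ for which the frame has a $j$-fan from $y$ to $A\cup P_1\cup P_n$. To \emph{coarsen} is to retain an interval of beads and merge consecutive ones, keeping one designated piece in each. This lowers neither the width nor $\phi$.

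Extend the beads to a partition of a component of $G-A$. Colour each quadruple $i_1<i_2<i_3<i_4$ according to whether an edge joins the beads indexed by $(i_1,i_2]$ to those indexed by $(i_3,i_4]$. A large homogeneous set with such edges gives a $K_{k+2}$ minor. By Ramsey's theorem, we can therefore coarsen so that nonconsecutive beads are nonadjacent. All neighbours of the beads outside the frame lie in two connected sets $R_1,R_2$, formed by the discarded ends. We repeat this preparation whenever the necklace changes.

Suppose that many beads contain a chosen vertex with a neighbour in the same set $R_i$. Apply Theorem~\ref{thm:inputs}(5) in $R_i$. After merging beads, we can add either a new vertex of $A$ or a new path running through the beads in order, together with the joining paths. Call this an \emph{enlargement}. It increases the width. It also gives each retained chosen vertex a path to $A\cup P_1\cup P_n$ whose other vertices are new.

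\step{Small width.}
Enlarge until the width is at least $k$, or until a long interval of beads has no neighbour in $R_1\cup R_2$. In the latter case, split the interval into many long runs. Pass to a run of larger width whenever one exists. Unless the width reaches $k$, we end with many runs of the same width $c<k$. Each contains $c-|A|$ vertices that, together with $A$, separate the ends of the frame. Choose such separators far apart and in an interval whose beads avoid $U$. This is possible because every bead meeting $U$ meets $U\cap U'$. They define a strip in $G$ itself. Inseparability gives the attachments required in (S2) and (S4), and the other properties are immediate.

\step{Local fans.}
Now let the width be at least $k$. Suppose that $\phi(y)=j<k$. By submodularity there is a unique smallest set $F\ni y$ that avoids $A\cup P_1\cup P_n$ and has $j$ neighbours in the frame. It is connected. It contains no whole bead, since every such set has at least $k$ neighbours. Hence every bead meeting $F$ also meets its boundary, and $F$ lies in fewer than $k$ consecutive beads. Inseparability gives a vertex of $F$ with a neighbour in $R_1\cup R_2$.

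If many pieces contain such a vertex $y$, enlarge using these vertices of the sets $F$, keeping each $F$ in the same bead as $y$. Every old set containing $y$ and having only $j$ neighbours contains $F$, so $\phi(y)$ increases. If few pieces contain such a vertex, coarsen to discard them. After at most $bk$ enlargements, $\phi(y)=k$ throughout.

Each vertex of $D$ is attached to the union of the designated pieces more than $k$ beads from the ends. Take the corresponding fans. Stop each path when it reaches $A$ or has met $k$ beads. If it reaches one of the pieces first, add a fan from its end in the frame, stopped by the same rule. All these paths meet boundedly many beads. After deleting fewer than $k$ vertices, each surviving vertex of $D$ can use them to reach $A$ or a bead with no deleted vertex.

\step{Cuts.}
Choose a long interval of inner beads avoiding these paths and $U$. Delete the edges from it to $R_1\cup R_2$. Put $q=k-|A|$, and select beads far apart in this interval. In each selected bead, contract edges for as long as the frame minus $A$ has $q$ disjoint $P_1$--$P_n$ paths. At the end, that bead meets a $q$-set separating $P_1$ from $P_n$ in the frame minus $A$. Such a set lies within $q$ consecutive beads. Indeed, a bead disjoint from it lies on one side of it and meets all $q$ paths.

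These sets and $A$ define a strip with $c=k$. In each cell choose a designated piece with $k$ unchanged beads on either side, inside that cell. Delete fewer than $k$ vertices, other than a given vertex $y$ of the piece. Some bead on each side is untouched. By its fan, $y$ reaches $A$ or one of these beads. Each bead is joined to the terminals by $q$ disjoint paths and by its edges to $A$, so $y$ reaches a terminal. This proves (S2). The paths reserved above prove (S4) in the same way.
\end{proof}

\subsection{Joining the ends}
Fix a strip as in Lemma~\ref{lem:strip}, with $M$ large. Choose a linkage in each cell, and use these linkages to identify all terminal sets with one set of $c$ \emph{positions}. The \emph{type} of a cell records the permutations given by its routings, together with the pairs that touch or cross in each. There are boundedly many types. Fix a type shared by many of the \emph{central} cells $B_2,\dots,B_{M-1}$. The group $\Gamma$, classes and neighbours now refer to this type.

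We regard the central cells as carrying $c$ disjoint connected \emph{strands} from $O_1$ to $I_M$. Boundedly many cells of the chosen type realize any element of $\Gamma$. By conjugating, we can make two neighbouring strands adjacent, or make two strands of one class cross, and then return every strand to its position. At a cross we may end two branch sets and start two new ones, each adjacent to both old ones. A strand outside $A$ can be divided into two adjacent sets in any cell.

Suppose that outcome (2) of Theorem~\ref{thm:cell} holds for the chosen type. Put
\[
m=|J|,\qquad h=|T|,\qquad r=k-m-h,
\]
so that $0\le r\le m$. Call the strands in $J\cup T$ \emph{active}.

\begin{lemma}\label{lem:return}
Choose $r$ active positions outside $A$ in $O_1$, and $r$ such positions in $I_M$. There are $r$ disjoint paths joining the two sets and otherwise avoiding the active strands. Within the central cells, they otherwise use only inactive strands.
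\end{lemma}
\begin{proof}
Delete all central vertices except the $2r$ chosen ones and the inactive strands. Suppose that a set $\Sigma$ of fewer than $r$ vertices separates the chosen sets. Take beads $P\subseteq B_1$ and $P'\subseteq B_M$ avoiding $\Sigma$. Each is reached from the corresponding chosen set along a track avoiding $\Sigma$. Thus $\Sigma$ separates $P$ from $P'$.

Each of the $c-m-h$ inactive strands extends to a $P$--$P'$ path, and these paths contain distinct vertices of $\Sigma$. This is impossible if $c=k$. If $c<k$, then $G'=G$, and at most $k-c-1$ vertices of $\Sigma$ remain. A $P$--$P'$ path avoiding $O_1$ does not enter the part of the strip between $P$ and $P'$. Hence those remaining vertices and $O_1$ separate $P$ from $P'$ in $G$. Both beads meet $W$, contrary to inseparability.
\end{proof}

We call these paths \emph{returns}. Permuting $J$ near the right end lets us match the sets on its strands to the returns as we wish.

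\begin{lemma}\label{lem:ring}
We have $m=1$.
\end{lemma}
\begin{proof}
Suppose that $m\ge2$. We construct a $K_{k+2}$ minor.

Let $q=2p$ be positive, even and at most $m$. Cut the circle $\R/(2p+1)\mathbb Z$ at $1/2$. Spread the resulting interval along the central cells, with many cells of the chosen type in each half-unit. For every integer $i$ modulo $2p+1$, let two branch sets occupy two strands of $J$ during the arc $[i,i+p]$. This uses $q$ strands at all times. At each integer, a cross replaces the two ending sets by the two starting sets. Any two arcs share an open interval or an endpoint. In every half-unit, make all sets on neighbouring strands adjacent. The $2q+2$ sets are then pairwise adjacent.

Each other active strand is a further branch set. This gives $m+q+h+2$ sets in all. The $q$ sets whose arcs contain $1/2$ must still be connected by returns, and the strands of $T$ must be pairwise adjacent. If $r=m$, the latter holds by Theorem~\ref{thm:cell}.

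\step{Case 1. $r<m$.}
Let $q$ be the least positive even integer with $q\ge r$. Discard $q-r$ of the sets whose arcs contain $1/2$, and connect the others by returns. Exactly $k+2$ sets remain. Beyond the construction only $r<m$ strands of $J$ are needed. Use segments of an unused one to join each pair of strands of $T$.

\step{Case 2. $r=m$ is even.}
Take $q=m$.

\smallskip
In the remaining cases $r=m$ is odd. Take $q=m-1$, and let $\sigma$ be the remaining strand of $J$. We have $k+1$ sets and one unused return.

\step{Case 3. Some strand $\tau$ of $T$ is not an apex.}
Divide $\sigma$ at $p+3/2$ and $\tau$ at $3/2$. Use the extra return to join the right part of $\sigma$ to the left part of $\tau$. This replaces two sets by three pairwise adjacent sets. Each of the three is present outside one arc with half-integer endpoints and length at most $p$. It therefore overlaps every arc $[i,i+p]$ in an open interval. We obtain $k+2$ pairwise adjacent sets.

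\step{Case 4. $T\subseteq A$.}
Every position is active. Otherwise a shortest path through a bead, from a track of $J$ to an inactive track, would give another neighbour of $J$. Hence $T=A$, $k=2m+|A|$ and $c<k$. In particular, $G'=G$.

Consider a long interval of central cells that has many cells of the chosen type on both sides. For a cell $B_i$ in it, let $n_i=|(W\cap V(B_i))\setminus I_i|$. Let $e_i$ count the edges of $G[W]$ in $B_i$ that are not inside $I_i$. Applying~\eqref{eq:dense} to the vertices of $W$ strictly inside the interval gives $\sum_i(e_i-kn_i)\ge-C-k^2$. Thus some cell has $e_i\ge kn_i>0$.

The cell $B_i-A$ has $m$ tracks. Let $H$ be its subgraph induced by $W$, together with the complete graph on its left terminals. Then $H$ has $n_i+m$ vertices and at least $2mn_i+\binom m2$ edges. This forces $n_i>2m$, and~\eqref{eq:count} gives $\nu_{2m}(H)>0$. By inseparability, every interior vertex of $H$ has a $2m$-fan to the terminals. Theorem~\ref{thm:triple}, with $2m$ in place of $k$, gives a triple cross.

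Place this cell at the point $1$. Replace $\sigma$ by two sets occupying $[1,p+3/2]$ and $[p+3/2,2p+2]$, using the extra return. They are adjacent at $p+3/2$. The first overlaps every arc except the one ending at $1$, and the second overlaps every arc except the one starting at $1$. Thus three sets end at $1$ and three start there, and we need all nine adjacencies except the one between the two new sets. After permuting $J$, the triple cross supplies them. Again we have $k+2$ sets.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Rooted cliques and Theorem~\ref{thm:aux}}
For Theorem~\ref{thm:aux}, let $X$ be the $k$-clique and apply Lemma~\ref{lem:cone} with $Y=V(G)\setminus X$. The double cone is a $K_{k+2}$ model. The next lemma finds a substitute for this clique in a large dense graph.

\begin{lemma}\label{lem:clique}
In the setting of Section~\ref{sec:strips}, let $|W|$ be sufficiently large. There are a minor $G'$ respecting $U$ and a set $X$ avoiding $U\setminus U'$ such that every vertex of $D$ is attached to $X$ in $G'$. Either $X$ is a $k$-clique, or it has $k+1$ vertices and at most one nonadjacent pair. In particular, any $k$ vertices of $X$ root a $K_k$ minor in $G'[X]$.
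\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:strip}. In outcome (1), at most $C$ of the given components meet $U$. Contract $k$ others into distinct vertices of $A$, and take $X=A$. Inseparability gives each vertex of $D\setminus A$ a $k$-fan to $A$ within its own component.

Now consider a strip, and apply Theorem~\ref{thm:cell} and Lemma~\ref{lem:ring} to the chosen type. They give $c\ge k-1$. If $c=k-1$, all positions are pairwise neighbours. Divide a strand outside $A$ into two parts, and make each adjacent to all other strands. Contracting the central strands gives a $k$-clique $X$.

If $c=k$, some position outside $A$ is a neighbour of all others. This is clear unless $m=1$ and $h=k-2$. In that case the $k-1$ active positions are pairwise neighbours. A shortest path through a bead shows that the last position touches an active position outside $A$, which has the required property. Divide its strand into many segments. Make the first and last adjacent to all other strands, and use the intermediate segments to join the other strands pairwise. Contracting gives a set $X$ of $k+1$ vertices with at most one nonadjacent pair.

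Let $w\in D\setminus A$, and let $\Sigma$ be a set of fewer than $k$ other vertices. Choose beads $P\subseteq B_1$ and $P'\subseteq B_M$ avoiding $\Sigma$. Extend the fan from (S4) along the tracks to $A\cup P\cup P'$. One path avoids $\Sigma$, so $w$ reaches an apex or, by symmetry, $P$. There are $c$ disjoint paths from $P$ to $X$ in $B_1$. Hence $w$ reaches $X$ unless $c=k-1$ and $\Sigma$ lies on these paths. In that case, some path of the fan ends in $O_M\setminus A$, because $|I_1|=k-1$. It continues through $P'$ to the right part of the divided strand and avoids $\Sigma$. Thus $w$ is attached to $X$.
\end{proof}

A \emph{marked graph} is a pair $(G,W)$, where $G$ has no $K_{k+2}$ minor and $W$ is $k$-inseparable. When an edge is contracted, the new vertex is marked if either end was. The result is a marked graph unless both ends lie in the separator of a separation of order $k$ splitting $W$. Put
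\[
\xi(W)=e(W)-k|W|+\binom{k+1}2.
\]

\begin{lemma}\label{lem:sides}
For every $C$ there is $N$ such that each marked graph satisfying~\eqref{eq:dense} has the following properties.
\begin{enumerate}
\item Let $(U,U')$ have order $k$ and split $W$, and suppose that $W'=W\cap U'$ has at least $N$ vertices. Then $G[U]$ has no double cone rooted at $U\cap U'$. Moreover, $\nu_k(G[W'])=\nu_k(G[W])$ and $\xi(W')\ge\xi(W)$, with equality in the latter only if $U\cap U'\subseteq W$.
\item If $G$ is $(k+1)$-connected, $W=V(G)$ and $|W|\ge N$, then every vertex of degree at most $C$ has an edge in at most $k-1$ triangles.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the set $W'$ satisfies~\eqref{eq:dense} with constant $C+k^2$. Apply Lemma~\ref{lem:clique} to $W'$, with $D$ consisting of one vertex of $W\setminus U'$. Its fan joins $U\cap U'$ to $k$ vertices of $X$ by disjoint paths avoiding $U\setminus U'$. A double cone would therefore extend to a $K_{k+2}$ model. Hence neither condition of Lemma~\ref{lem:cone} holds in $G[U]$ for $Y=W\setminus U'$. Lemma~\ref{lem:sub} gives the statement on stresses. Also $\rho\le0$, with equality only if every separator vertex has a neighbour in $Y$. This gives the statement on $\xi$.

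For (2), suppose that $v$ is a counterexample, and put $L=G[N(v)]$. Its minimum degree is at least $k$. Apply Lemma~\ref{lem:clique} to $G-v$, with $U=D=V(L)$ and all vertices marked. If $V(L)\subseteq X$, then $L=K_{k+1}$. Otherwise Lemma~\ref{lem:link} gives a connected set $F$ and $k$ paths to $X$. Together with $v$ and the rooted $K_k$, they form a $K_{k+2}$ model. Both alternatives are impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stress}}
We use induction on $k$.

\begin{lemma}\label{lem:bounded}
There is $C_0$ such that every marked graph has $\xi(W)\le C_0$.
\end{lemma}
\begin{proof}
For a sufficiently large $j$, suppose that some marked graph has $\xi(W)\ge j$, and minimize $|V(G)|+|W|$. Then $|W|$ is large and~\eqref{eq:dense} holds with $C=0$. By Lemma~\ref{lem:sides}(1), no separation of order $k$ splits $W$. Every contraction therefore gives a marked graph. Minimality shows that $W=V(G)$ and that every edge lies in at least $k$ triangles. The graph is $(k+1)$-connected and has a vertex of bounded degree, contrary to Lemma~\ref{lem:sides}(2).
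\end{proof}

Call a marked graph \emph{stressed} if $\nu_k(G[W])>0$. Suppose that the theorem fails. By Lemma~\ref{lem:bounded}, there is a largest integer $j$ for which stressed marked graphs with $\xi(W)=j$ have arbitrarily many marked vertices. Choose $N_1$ so that no stressed marked graph with $|W|\ge N_1$ has $\xi(W)>j$. Subsets of inseparable sets are inseparable. Hence Lemma~\ref{lem:bounded} shows that every marked graph with $\xi(W)=j$ satisfies~\eqref{eq:dense} with constant $C_0-j$. We may assume that $N_1>2k$ and that $N_1$ is large enough for Lemma~\ref{lem:sides} with this constant. A stressed marked graph with $\xi(W)=j$ and $|W|\ge N_1$ is called \emph{critical}.

\begin{lemma}\label{lem:nosplit}
In a critical graph, no separation $(U,U')$ of order $k$ splits $W$ and has $|W\cap U'|\ge2N_1$.
\end{lemma}
\begin{proof}
Choose a counterexample minimizing $|U\setminus U'|$. Put $X=U\cap U'$ and $W'=W\cap U'$. By Lemma~\ref{lem:sides}(1), the pair $(G,W')$ is critical and $X\subseteq W$.

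Suppose that a separation $(V_1,V_2)$ of order $k$ splits $W$ and has a vertex of $U\setminus U'$ in its separator. That vertex is not in $W'$. If the separation splits $W'$, Lemma~\ref{lem:sides}(1) gives a stressed set of size at least $N_1$ with $\xi>j$. We may therefore assume that $W'\subseteq V_2$. Both $(U\cap V_1,U'\cup V_2)$ and $(U\cup V_1,U'\cap V_2)$ split $W$, so submodularity gives both order $k$. The first contradicts minimality.

Thus contracting any edge with an end in $U\setminus U'$ gives a marked graph. By minimality, every vertex there is marked. Choose $v\in U\setminus U'$. The other vertices of $U$ remain attached to $X$ in $G[U]-v$. If every edge at $v$ lies in at least $k$ triangles, Lemma~\ref{lem:link} gives a double cone, contrary to Lemma~\ref{lem:sides}(1). Hence we can contract an edge at $v$ and obtain a critical graph. Minimality forces $U\setminus U'=\{v\}$, so $N(v)=X$. The set $X$ is not a clique, by Lemma~\ref{lem:cone} applied to $W\setminus X$. Contracting $v$ into an end of a nonedge of $X$ increases $\xi$ and preserves a stress, a contradiction.
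\end{proof}

Let $\mathcal G$ consist of the graphs $G$ with at least $4N_1$ vertices for which $(G,V(G))$ is critical. By Lemma~\ref{lem:nosplit}, we can contract or delete the unmarked vertices of a large critical graph one at a time. Hence $\mathcal G$ has arbitrarily large members. Its members are $(k+1)$-connected. Each edge lies in at least $k-1$ triangles, since otherwise contracting it would increase $\xi$. Call an edge \emph{neutral} if it lies in exactly $k-1$ triangles. Contracting a neutral edge in a large member gives another member.

No large member has a vertex $x$ adjacent to all others. Indeed, $G-x$ would be $(k-1)$-connected and have no $K_{k+1}$ minor. It would have $j$ edges more than the bound for $k-1$, and a nonzero $(k-1)$-stress by Theorem~\ref{thm:inputs}(3). This contradicts the induction hypothesis.

Let $a\ge0$ be the largest integer such that members of $\mathcal G$ contain $K_{a,n}$ as a subgraph for arbitrarily large $n$. Then $a\le k$. Choose $\Delta$ so that no member contains $K_{a+1,\Delta}$. For a sufficiently large $n$, choose a smallest member $G$ containing $K_{a,n}$, and let $A$ be the part of size $a$.

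This subgraph is spanning. Otherwise, by Theorem~\ref{thm:inputs}(4), some vertex outside it has boundedly many neighbours outside it. That vertex has fewer than $a+\Delta$ neighbours inside it. By Lemma~\ref{lem:sides}(2) it has a neutral edge, whose contraction contradicts minimality.

Thus $A$ is complete to $G-A$, and $G-A$ has maximum degree less than $\Delta$. Every vertex outside $A$ has a neutral edge. No neutral edge joins $A$ to $G-A$, since contracting it would create a vertex adjacent to all others. All these statements persist through boundedly many contractions of neutral edges in $G-A$.

Fix $x\notin A$, and repeatedly contract a neutral edge $xy$ into $x$. Each step changes $d(x)$ by $d(y)-k-1\ge0$. Since $d(x)<a+\Delta$, there is a run of $\Delta^3$ consecutive steps in which $d(y)=k+1$. In such a step,
\[
N(y)=\{x,y'\}\cup S,\qquad S=N(x)\cap N(y),\qquad |S|=k-1,
\]
where $y'\notin A$ is not adjacent to $x$. The edge $yy'$ lies in at least $k-1$ triangles, so $y'$ is complete to $S$. The step simply deletes $y$ and adds $xy'$.

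We have $A\subseteq S$. If $A=S$, any $z\in A$ has a nonneighbour in $A$, and $yz$ lies in at most $2+(k-3)$ triangles. It would be a neutral edge meeting $A$. Hence $S\setminus A\ne\varnothing$ at every step.

Let $G_0$ be the graph at the start of the run. The edges $yy'$ form fewer than $\Delta$ disjoint paths in $G_0$, starting at the vertices of $N(x)\setminus A$. Each step extends one path, and its set $S$ contains the current end of another. Thus there are two paths $P,Q$ such that, in at least $\Delta$ steps extending $Q$, the set $S$ meets $P$. In particular, at least $\Delta$ vertices of $Q$ have a neighbour in $P$.

Write $P=p_0p_1\cdots p_\ell$, and contract its edges in order, starting from $G_0$. We claim that each is neutral when contracted. Let $z\notin\{p_0,\dots,p_{i+1}\}$ be adjacent in $G_0$ to $p_{i+1}$ and to some $p_l$ with $l\le i$. In the original run, $p_{i+1}$ was not adjacent to $x$ before $p_i$ was removed. Hence $z\ne x$, and $z$ was not removed before $p_i$. When $p_l$ was removed, $z$ therefore belonged to $S$, and so $z$ is adjacent to $p_{l+1}$. Repeating this argument shows that $z$ belongs to the set $S$ of the step removing $p_i$. There are at most $k-1$ such vertices, as claimed.

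The resulting member of $\mathcal G$ has a vertex outside $A$ with at least $\Delta$ neighbours outside $A$. It contains $K_{a+1,\Delta}$, a contradiction. Theorem~\ref{thm:stress} follows, and with it Theorem~\ref{thm:main}.\qed

\end{document}
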